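# Online Model Selection with Bounded Memory: Sharp Limits for Adaptive Nonparametric Estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Single-pass estimators are expected to match batch accuracy while storing little more than the fitted model. We study when this is possible. To select among $K$ uncorrelated candidates of signal strength $\rho$, any single-pass procedure needs order $(\log K)^2/\rho^2$ bits or $K^{\Omega(1)}$ samples. This bound is sharp, and it proves the conjecture of Garg, Kothari, Liu and Raz on learning noisy parities. A second inequality gives the sharp dependence on the sample size. From it we derive the minimax risk over Barron and Besov classes as a function of sample size and memory, up to logarithmic factors. One adaptive method attains these rates. For Barron's class the curse of dimensionality returns, and for bounded variation in two or more dimensions a rate-optimal estimator needs nearly as much memory as the data.

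## 1. Introduction

Online nonparametric estimation aims for the accuracy of a batch fit without keeping the data. Over a Sobolev ellipsoid of known smoothness this aim has been met. Sieve stochastic gradient descent is rate-optimal, and its memory is within logarithmic factors of what is needed to write down an accurate answer [1]. To handle unknown tuning parameters, Zhang and Lei [2] proposed weighted rolling validation (wRV), which trains several candidates side by side and scores each on incoming samples. They proved that it selects the best candidate under stability conditions.

Every candidate in such a scheme occupies memory. A short list is enough when only a smoothness index is unknown. It is not enough when the estimator must also discover where the signal lies, in space or in frequency, as wavelet methods and neural networks do. Can some other online procedure carry out this search cheaply?

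We show that in general none can. There are two elementary ways to search with $B$ bits: validate about $B$ candidates at a time, or store about $B$ samples and analyze them as a batch. Up to logarithmic factors, the better of the two is optimal.

- Theorem 4.1 determines, up to a constant factor, the memory needed to avoid a number of samples polynomial in the number of candidates.
- Theorem 4.3 determines, up to logarithmic factors, the sample size needed with less memory.
- Theorems 5.1 and 5.2 give the resulting minimax rates.

For example, over Barron's class in dimension $d\ge4$ with $\sqrt n\le B\le n$, the best single-pass risk is
$$n^{-(d+2)/(2d+2)}+B^{-1/2}n^{-1/d}$$
up to logarithmic factors. The first term is the batch rate. The second shows that once memory is the bottleneck, more data helps only at the rate $n^{-1/d}$.

**Related work.** The memory lower bounds for online nonparametric regression in [1, 3] have the order of the length of the answer. Wu, Wang and Deng [4] found an additional logarithmic cost in Gaussian mean estimation. Adaptive online estimation over Besov classes is studied in [5], and Besov rates under communication constraints in [6]. To our knowledge, polynomial gaps between working memory and answer length were not known for classical smoothness classes.

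Such gaps are known for sparse high-dimensional problems [7, 8]. Raz [9] proved that learning a $D$-bit parity needs $\Omega(D^2)$ bits or exponentially many samples, and [10] covers more general problems. Garg, Kothari, Liu and Raz [11] obtained $\Omega(D^2/\rho)$ for labels with correlation $\rho$ and conjectured $\Omega(D^2/\rho^2)$. Dagan and Shamir [12] proved $nB\gtrsim K/\rho^2$, up to logarithms, for uncorrelated candidates. Their result extends to several passes, but under pairwise uncorrelatedness alone it needs $\rho\lesssim K^{-3}$. They left the true range of validity open. Our applications need much stronger signals than this.

**Notation.** We write $[n]=\{1,\dots,n\}$ and $a\wedge b=\min(a,b)$. For vectors, $x\cdot y$ is the inner product, $x\circ y$ the entrywise product and $|x|_p$ the $\ell_p$ norm. The $\sigma$-algebra of the first $t$ samples is $F^t$, and logarithms are natural. Constants $c,C$, and those hidden in $\lesssim$ and $\asymp$, are absolute in the selection results. In the regression results they may depend on the function class and on the basis used. We write $a\approx b$ when $a/b$ and $b/a$ are at most $C(\log n)^C$ for all large $n$.

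## 2. Finite-Memory Estimators and the Problem of Online Model Selection

A *$B$-bit procedure* reads IID samples $U_1,\dots,U_n$. Starting from a fixed $M_0$, it maintains
$$M_t=\mathrm{Update}_t(M_{t-1},U_t)\in\{0,1\}^B,$$
and it outputs a function of $M_n$. These maps are arbitrary and may depend on a random seed independent of the data. Neither the seed nor the computation within a step is charged. Every finite-precision implementation of stochastic gradient descent or wRV has this form.

### 2.1 Selection among Weak Candidates

The data come from one of $P_1,\dots,P_K$, and the task is to decide which. We take $n,K\ge2$.

**Assumption 2.1.** There is a law $P_0$ with $dP_j=(1+g_j)\,dP_0$, where $|g_j|\le\rho\le1/2$ and $\mathbb E_0[g_jg_k]=0$ for $j\ne k$.

Necessarily $\mathbb E_0g_j=0$. We write $g=(g_1,\dots,g_K)$.

**Example 2.1 (Noisy parities).** Let $X$ be uniform on $\{0,1\}^D$. Let $Y\in\{\pm1\}$ have regression function $\rho(-1)^{j\cdot X}$ for an unknown $j\in\{0,1\}^D$. For $\rho\le1/2$, Assumption 2.1 holds with $K=2^D$, $P_0$ uniform and $g_j=\rho Y(-1)^{j\cdot X}$.

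### 2.2 Nonparametric Regression

Let $X$ be uniform on $[0,1]^d$ and $Y=f(X)+\epsilon$, with independent $\epsilon\sim\mathcal N(0,1)$. Define
$$\mathcal R(n,B;\mathcal F)=\inf_{B\text{-bit procedures}}\ \sup_{f\in\mathcal F}\ \mathbb E\|\hat f-f\|_{L_2}^2 .$$
We assume $\log^3n\le B\le n$. For a smoothness index $s>0$, put $\alpha=s/d$.

Order the real trigonometric basis $\phi_1,\phi_2,\dots$ by the length of the frequency. The periodic *Barron class* is
$$\mathcal A^s=\Big\{\sum_k\theta_k\phi_k:\ \sum_kk^{\alpha}|\theta_k|\le1\Big\}.$$
The case $s=1$ is the Fourier moment condition used in the theory of shallow neural networks [13].

For $1\le p\le2$ and an integer $r\ge s$, the bounded *Besov class* is
$$\mathcal B_p^s=\{f:\ \|f\|_\infty\le1,\ \ \omega_r(f,u)_p\le u^s\text{ for all }u>0\},$$
where $\omega_r(f,\cdot)_p$ is the $r$-th modulus of smoothness in $L_p$. The case $p=2$ describes Sobolev-type smoothness. The case $s=r=p=1$ is bounded variation.

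## 3. Methods: Rotating Validation with a Stored Batch

We treat each basis function as a candidate and apply hard thresholding [14] on a schedule that fits in memory. The basis is divided into $O(\log n)$ *levels*, and $K$ denotes the size of a level.

- For $\mathcal A^s$, the levels are $\{\phi_k:K\le k<2K\}$ with $K=2^j\le n^\gamma$. Here $\gamma\ge1/(2\alpha)$ is any fixed number.
- For $\mathcal B^s_p$, we use Alpert's wavelets [15], which are piecewise polynomials of degree below $r$. Level $j$ has $K\asymp2^{jd}$ members, each bounded by $C\sqrt K$. We keep the levels with $K\le\sqrt{nB}$.

Set
$$m=\Big\lfloor\frac{B}{C\log^2n}\Big\rfloor,\qquad \sigma_K^2=\frac1n+\frac{K\wedge n}{nB},\qquad \eta_K=\sigma_K\log^4n .$$

**Algorithm 1.** Run the following for all levels in parallel.

1. If $K\le n$, split the level into $\lceil K/m\rceil$ groups of size at most $m$. Split the stream into as many segments of equal length. During the $i$-th segment, compute the average $\hat\theta$ of $Y\phi(X)$ for each $\phi$ in the $i$-th group.
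2. If $K>n$, compute these averages at output time from the first $m$ samples, which are stored.
3. In each level, retain the $m$ largest coefficients seen so far among those with $|\hat\theta|\ge\eta_K$.
4. Return the sum of the retained terms $\hat\theta\phi$. Return zero instead if its norm exceeds $n$.

Responses are clipped to $[-n,n]$, and stored numbers are rounded to precision $n^{-C}$. Each level then takes $O(m\log n)$ bits, so the total is at most $B$ for a suitable constant in $m$. Given $\gamma$ or $r$, the method does not use $s$ or $p$. Restarting it on epochs of doubling length removes the need to know $n$.

**Lemma 3.1.** Let $f$ belong to either class. With probability at least $1-n^{-3}$, the following holds for every level. If its coefficients satisfy $|\theta|_p\le a_K$ with $1\le p\le2$, and $|\theta|_2^2\le e_K$, then its contribution to $\|\hat f-f\|^2_{L_2}$ is at most a constant times
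$$\min\{K\eta_K^2,\ \eta_K^{2-p}a_K^p,\ e_K\}+\mathbb 1(K>m)\min\{m^{1-2/p}a_K^2,\ e_K\}.\tag{1}$$

The proof is given in Appendix D.

## 4. Limits of Online Model Selection

Our first result is sharp in the memory.

**Theorem 4.1.** There are absolute constants $c,C>0$ with the following property. Suppose Assumption 2.1 holds and
$$\rho\le c,\qquad B\le c\,\frac{(\log K)^2}{\rho^2},\qquad n\le K^{1/20}.$$
Then the output $\hat\jmath$ of any $B$-bit procedure satisfies $K^{-1}\sum_jP_j(\hat\jmath=j)\le CK^{-1/40}$.

**Corollary 4.2 (The conjecture of [11]).** In Example 2.1, for any $0<\rho<1$, a single-pass learner that recovers $j$ with probability at least $1/2$ needs $\Omega(D^2/\rho^2)$ bits or $2^{\Omega(D)}$ samples.

For $\rho\le c$ this is Theorem 4.1. For $\rho>c$ it follows from the $\Omega(D^2/\rho)$ bound of [11]. Storing $O(D/\rho^2)$ samples of $D+1$ bits solves the problem, so the order is optimal.

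Our second result is sharp in the sample size. Let $\mathrm{TV}_j$ be the total variation distance between the laws of the output under $P_j$ and $P_0$. Put $\Lambda=\log(nK)$.

**Theorem 4.3.** Under Assumption 2.1, every $B$-bit procedure with $B\ge\Lambda$ satisfies
$$\frac1K\sum_j\mathrm{TV}_j\le C\Lambda^3\rho\sqrt B\Big(1+\sqrt{n/K}\Big).\tag{2}$$
If the sets $\{g_j\ne0\}$ are disjoint and each has $P_0$-probability at most $1/K$, then
$$\frac1K\sum_j\mathrm{TV}_j\le C\Lambda^3\rho\Big(1+\sqrt{nB}/K\Big).\tag{3}$$

The proofs are presented in Appendices A and B.

**Remark 4.1.** The average probability of correct selection is at most $1/K+K^{-1}\sum_j\mathrm{TV}_j$. Up to logarithms, selection therefore requires $B\gtrsim\rho^{-2}$ or $nB\gtrsim K\rho^{-2}$. In Example 2.1, storing a batch attains the first bound, and rotating through $B\le K$ candidates at a time attains the second. For one pass, the tradeoff of [12] thus holds whenever $B\rho^2$ is polylogarithmically small. This range cannot be widened in general, except by logarithmic factors.

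### 4.1 Sketch of the Analysis and Key Technical Ingredients

We condition on the seed, so the procedure is deterministic. As in [9, 10], we abandon a candidate once the state favors it too strongly. Fix $H>1$, set $y_0^j=z_0^j=1$, and define functions of $M_t$ by
$$y_t^j=\mathbb E_0\big[z_{t-1}^j\{1+g_j(U_t)\}\mid M_t\big],\qquad z_t^j=y_t^j\,\mathbb 1(y_t^j\le H).$$
Let $\tau_j$ be the first $t$ with $y_t^j>H$, or $\infty$ if there is none.

**Lemma 4.4.** For every bounded function $v$,
$$\mathbb E_j\big[v(M_{t-1},U_t)\mathbb 1(\tau_j\ge t)\big]=\mathbb E_0\big[v(M_{t-1},U_t)\,z_{t-1}^j\{1+g_j(U_t)\}\big].$$
Moreover, $P_j(\tau_j=t)=\mathbb E_0[y_t^j\mathbb 1(y_t^j>H)]$, and $P_j(M_t\in E,\tau_j>t)=\mathbb E_0[z_t^j\mathbb 1(M_t\in E)]$ for every set $E$ of states.

The next lemma says that a mixture of candidates correlates strongly with few samples, even if it is chosen after seeing them. Its proof combines Maurey's sampling argument with level sets, as in the restricted isometry bounds of [16, 17].

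**Lemma 4.5.** Let $G_1,\dots,G_n\in[-1,1]^K$ be adapted to $(F^l)$, and let $1\le\beta\le\Lambda$. With probability at least $1-e^{-3\Lambda}$, for all probability vectors $w$ and all $\delta\in\{1/2,1/4,\dots\}$,
$$\#\{l:|w\cdot G_l|>\delta\}\le e^\beta\sum_l\mathbb P\big(|w\cdot G_l|>\delta/3\mid F^{l-1}\big)+\frac{C\Lambda^2}{\beta\delta^2}.$$

Both lemmas are proved in Appendix C.

For Theorem 4.1, we trace the evidence in the state backward in time and show that it comes from about $B/\log K$ samples. The difficulty is that the relevance of a sample depends on both earlier and later samples. We break this dependence by keeping each relevant sample with probability $1/2$ and doubling its signal, in the spirit of decoupling by random selectors [18]. Lemma 4.5 then limits the log-likelihood ratio of almost every candidate to order $\rho(\sqrt B+\log K)$.

For Theorem 4.3, we split time dyadically. The left half of an interval affects the right half only through one state, to which we apply a martingale bound. Accounting for memory over many time scales also appears in [19].

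## 5. Minimax Rates under a Memory Budget

**Theorem 5.1 (Barron classes).** If $d\ge2$ and $\alpha<1/2$, then
$$\mathcal R(n,B;\mathcal A^s)\approx n^{-\frac{2\alpha+1}{2\alpha+2}}+B^{-(2\alpha+1)}+\min\Big\{n^{-\alpha}B^{-1/2},\ (nB)^{-\frac{2\alpha}{2\alpha+1}}\Big\}.$$

**Theorem 5.2 (Besov classes).** For all $d\ge1$, $s>0$ and $1\le p\le2$,
$$\mathcal R(n,B;\mathcal B^s_p)\approx n^{-\frac{2\alpha}{2\alpha+1}}+B^{-2\alpha}+\mathbb 1(\alpha p<1)\Big\{B^{-\frac{\alpha p}{1-\alpha p}}+(nB)^{-\frac{\alpha p}2}\Big\}.$$

Algorithm 1 attains both rates. The proofs are presented in Appendices D and E.

Setting $B=n$ gives the batch rates. The terms involving only $B$ are the cost of storing an answer, and the terms involving both $n$ and $B$ are the cost of finding it. The table lists the exponent $b$ for which $B\approx n^b$ is needed to reach the batch rate.

| Class | To store the answer | To learn it in one pass |
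|---|---|---|
| Besov, $\alpha\ge\frac2p-1$ (includes $p=2$) | $\frac1{2\alpha+1}$ | $\frac1{2\alpha+1}$ |
| Besov, $\frac1p-\frac12<\alpha<\frac2p-1$ | $\frac1{2\alpha+1}$ | $\frac4{p(2\alpha+1)}-1$ |
| Bounded variation, $d\ge2$ | $1-\frac1d$ | $1$ |
| Barron, $s=1$, $d\ge4$ | $\frac d{2d+2}$ | $\frac{d^2-2}{d^2+d}$ |

**Remark 5.1 (Rolling validation).** The lower bounds apply to wRV with any candidates and any weights. On the Besov scale, the economy known for Sobolev classes is available exactly when $\alpha\ge2/p-1$.

**Remark 5.2 (Neural networks).** Batch-trained networks with about $\sqrt n$ units have risk at most about $n^{-1/2}$ on $\mathcal A^1$ [13]. Suppose such a network is trained in one pass by any optimizer that keeps polylogarithmically many bits per weight. For $d\ge5$, Theorem 5.1 forces the slower worst-case rate $n^{-1/4-1/d}$, up to logarithms. Reaching $n^{-1/2}$ takes about $n^{1-2/d}$ bits. Single-pass training therefore needs polynomially more parameters or auxiliary storage, however much computation is allowed.

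## 6. Discussion

Whether an online estimator can replace a batch estimator depends on how much searching the function class demands. Sobolev classes demand little. For bounded variation and Barron classes, the search costs polynomially more memory than the answer.

Our regression rates leave logarithmic gaps, and the upper bounds assume a uniform design. Step 2 of Algorithm 1 is economical in memory but may take time polynomial in $n^\gamma$. All results concern a single pass, and extending Theorems 4.1 and 4.3 to several passes remains open.

## Appendix A. Proof of Theorem 4.1

By enlarging $C$, we may assume $K$ is large. Take $H=K^{1/16}$. Unmarked probabilities and expectations are under $P_0$. Lemma 4.4 and $z_n^j\le H$ give
$$\sum_jP_j(\hat\jmath=j)\le H+\sum_{t=1}^n\pi_t,\qquad \pi_t=\sum_jP_j(\tau_j=t).$$
Since $n^2K^{-1/8}\le K^{-1/40}$, it suffices to prove $\pi_t\lesssim nK^{7/8}$ for each fixed $t$.

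**Step 1: a backward recursion.** Let $w_t\in\{0,1\}^K$ indicate the coordinates with $y_t^j>H$. It is a function of $M_t$, and
$$\pi_t=\mathbb E[w_t\cdot y_t]\ge H\,\mathbb E|w_t|_1.\tag{4}$$
Let $\xi_1,\dots,\xi_t$ be independent fair bits, independent of the data. For $l=t,t-1,\dots,1$, put
$$\Delta_l=(w_l\circ z_{l-1})\cdot g(U_l).$$
Call $l$ *active* if $|\Delta_l|>K^{7/8}$, and *kept* if it is active and $\xi_l=1$. Set
$$\tilde w_{l-1}=\begin{cases}w_l\circ\{1+2g(U_l)\}&\text{if $l$ is kept,}\\ w_l&\text{otherwise.}\end{cases}$$
Obtain $w_{l-1}$ by *erasing*, that is, setting to zero, the entries of $\tilde w_{l-1}$ that exceed $H/2$. Thus $0\le w_l\le H/2$ and $0\le\tilde w_l\le H$ entrywise. Each coordinate is erased at most once. Let $Z$ be the number of erased coordinates and $J$ the set of kept times.

The vector $w_l$ is a function of $M_l$ and of $(U_i,\xi_i)_{i>l}$, and the latter variables are independent of $F^l$. The definition of $y_l$ therefore gives
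$$\mathbb E[w_l\cdot y_l]=\mathbb E[w_l\cdot z_{l-1}]+\mathbb E\Delta_l.$$
Since $\xi_l$ is independent of $\Delta_l$,
$$\mathbb E[\tilde w_{l-1}\cdot z_{l-1}]=\mathbb E[w_l\cdot z_{l-1}]+\mathbb E[\Delta_l\mathbb 1(l\text{ is active})].$$
These two quantities differ by at most $K^{7/8}$. Erasing one entry lowers $\tilde w_{l-1}\cdot z_{l-1}$ by at most $H^2$, and $z_{l-1}\le y_{l-1}$. Summing over $l$ yields
$$\pi_t\le\mathbb E|w_0|_1+nK^{7/8}+H^2\mathbb EZ.$$
Supports only shrink, so $|w_0|_1\le(H/2)|w_t|_1$. By (4),
$$\pi_t\le2nK^{7/8}+2H^2\mathbb EZ.\tag{5}$$

**Step 2: few times are kept.** Let $N=\lceil12B/\log K+18\log K\rceil$. We claim that $P(|J|>N)\le2/K$.

Whether $l$ is active is determined by the data and $(\xi_i)_{i>l}$. In the backward scan, the bits at successive active times are therefore independent and fair. By Hoeffding's inequality, the probability that there are at least $N$ active times, and fewer than $N/3$ of the latest $N$ have $\xi_l=0$, is at most $e^{-N/18}\le1/K$.

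It remains to bound the event that the latest $N$ active times exist and at least $N/3$ of them have $\xi_l=0$. Condition on all the bits and on all $U_l$ with $\xi_l=1$. Fix a state $x$ and a set $T\subset[t]$ of size $N$ containing at least $N/3$ times with $\xi_l=0$.

Run the recursion from $w_t(x)$, treating exactly the times in $T$ with $\xi_l=1$ as kept. Under our conditioning, the resulting vectors $w_l^{x,T}$ are deterministic. If $M_t=x$ and $T$ is the set of the latest $N$ active times, then $w_l=w_l^{x,T}$ for every $l\in T$.

Consider $l\in T$ with $\xi_l=0$, and condition also on $F^{l-1}$. Then $z_{l-1}$ is fixed and $U_l\sim P_0$. Orthogonality and Chebyshev's inequality bound the conditional probability of
$$\big|(w_l^{x,T}\circ z_{l-1})\cdot g(U_l)\big|>K^{7/8}$$
by $KH^4/K^{7/4}=K^{-1/2}$. Multiply these bounds in increasing order of $l$, and sum over $(x,T)$. The total is at most
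$$2^Bn^NK^{-N/6}\le2^BK^{-N/12}\le1/K,$$
which proves the claim.

**Step 3: few coordinates are erased.** Apply Lemma 4.5 to $G_l=g(U_l)/\rho$ with $\beta=(\log K)/4$, and work on its event. Let $u$ be the uniform probability vector on any set of more than $\sqrt K$ coordinates. For each fixed such $u$, orthogonality gives $P(|u\cdot G_l|>\delta/3)\le9K^{-1/2}\delta^{-2}$. Hence, simultaneously for all such $u$,
$$\#\{l:|u\cdot G_l|>\delta\}\lesssim\delta^{-2}\log K.$$
The $i$-th largest of the numbers $|u\cdot G_l|$ is thus at most $C\sqrt{(\log K)/i}$. For every $T\subset[n]$ with $|T|\le N$, it follows that
$$\sum_{l\in T}u\cdot g(U_l)\le C\rho\sqrt{N\log K}\le C\rho(\sqrt B+\log K)\le\tfrac12\log(H/2).\tag{6}$$
The last step holds once $c$ is small enough.

Consequently, for each such $T$, at most $\sqrt K$ coordinates satisfy $\sum_{l\in T}g_j(U_l)>\frac12\log(H/2)$. Otherwise the uniform vector on those coordinates would violate (6).

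If coordinate $j$ is erased at time $l$, then $\prod_{i\in J\cap[l,t]}\{1+2g_j(U_i)\}>H/2$. Since $1+2x\le e^{2x}$, it is one of these exceptional coordinates for $T=J\cap[l,t]$. So $Z\le n\sqrt K$ whenever $|J|\le N$ and the event of Lemma 4.5 holds. These conditions fail with probability at most $3/K$, which gives $\mathbb EZ\le n\sqrt K+3$. Substituting into (5) proves $\pi_t\lesssim nK^{7/8}$. ∎

## Appendix B. Proof of Theorem 4.3

Take $H=2$. For arbitrary sets of states $E_1,\dots,E_K$, define
$$A_j=\{\tau_j\le n\}\cup\{M_n\in E_j\},\qquad\mathcal D=\sum_j\{P_j(A_j)-P_0(A_j)\}.$$
Suppose $\mathcal D\le\bar{\mathcal D}$ for every choice of these sets. Lemma 4.4 gives $P_j(\tau_j=t)\ge2P_0(\tau_j=t)$. Taking all $E_j$ empty therefore shows that $\sum_jP_0(\tau_j\le n)\le\bar{\mathcal D}$. In general,
$$P_j(M_n\in E_j)-P_0(M_n\in E_j)\le P_j(A_j)-P_0(A_j)+P_0(\tau_j\le n).$$
Hence $\sum_j\mathrm{TV}_j\le2\bar{\mathcal D}$, and it suffices to bound $\mathcal D$.

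**Step 1: an identity for $\mathcal D$.** Let
$$b_l^j=P_0\big(y_t^j>2\text{ for some }t\in[l,n],\text{ or }M_n\in E_j\ \big|\ M_l\big).$$
The stopped sequence $b^j_{l\wedge\tau_j}$ starts at $P_0(A_j)$ and ends at $\mathbb 1(A_j)$. By Lemma 4.4,
$$P_j(A_j)-P_0(A_j)=\sum_{l=1}^n\mathbb E_0\big[z_{l-1}^j\{1+g_j(U_l)\}(b_l^j-b_{l-1}^j)\big].$$
Whenever $z_{l-1}^j\ne0$, we have $b_{l-1}^j=\mathbb E_0[b_l^j\mid F^{l-1}]$. Since $\mathbb E_0g_j=0$, we obtain
$$\mathcal D=\sum_l\mathbb E_0[G_l\cdot b_l],\qquad G_l=z_{l-1}\circ g(U_l).$$
Under $P_0$, the $G_l$ are martingale differences with
$$|G_l|_\infty\le2\rho,\qquad\mathbb E_0[(w\cdot G_l)^2\mid F^{l-1}]\le4\lambda|w|_2^2.$$
Here $\lambda=\rho^2$ in general, and $\lambda=\rho^2/K$ in the setting of (3).

**Step 2: a dyadic decomposition.** Put $b_{n+1}=0$ and $\kappa_t=b_t-\mathbb E_0[b_{t+1}\mid M_t]$. Then $\kappa_t\ge0$ entrywise, and
$$b_l=\mathbb E_0\Big[\sum_{t\ge l}\kappa_t\ \Big|\ F^l\Big],\qquad\sum_{t=1}^n\mathbb E_0|\kappa_t|_1\le K.$$
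Thus $\mathcal D=\sum_{l\le t}\mathbb E_0[G_l\cdot\kappa_t]$. The terms with $l=t$ contribute at most $2\rho K$.

For each pair $l<t$, exactly one dyadic interval $I$ has $l$ in its left half $I^-$ and $t$ in its right half $I^+$. The remaining terms therefore sum to $\sum_I\mathbb E_0[W_I\cdot S_I]$, where
$$S_I=\sum_{l\in I^-}G_l,\qquad W_I=\mathbb E_0\Big[\sum_{t\in I^+\cap[n]}\kappa_t\ \Big|\ F^{\max I^-}\Big].$$
By the Markov property, $W_I$ is a function of one state, so it takes at most $2^B$ values. Its entries lie in $[0,1]$, so $|W_I|_2^2\le|W_I|_1$.

There are $O(\Lambda)$ possible lengths $L=|I^-|$. For each $L$ there are at most $n/L$ intervals, and over these $\sum_I\mathbb E_0|W_I|_1\le K$.

**Step 3: one interval.** Define
$$Q(w)=\sum_{l\in I^-}\big\{(w\cdot G_l)^2+\mathbb E_0[(w\cdot G_l)^2\mid F^{l-1}]\big\}.$$
As in [20], the inequality $e^{x-x^2/2}\le1+x+x^2/2$ gives $\mathbb E_0\exp\{a\,w\cdot S_I-a^2Q(w)/2\}\le1$ for fixed $w$ and $a$. Let $\bar Q$ be a deterministic function. Markov's inequality and a union bound over the values of $W_I$ give
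$$P_0\Big(W_I\cdot S_I>\sqrt{8B\bar Q(W_I)},\ \ Q(W_I)\le\bar Q(W_I)\Big)\le2^Be^{-4B}\le e^{-3\Lambda}.\tag{7}$$

To prove (2), apply Lemma 4.5 with $\beta=1$ to the vectors $G_l\mathbb 1(l\in I^-)/(2\rho)$. Multiply its conclusion by $4\delta^2$, and sum over the $O(\Lambda)$ dyadic values $\delta\in[1/(2n),1/2]$. For $0\le x\le1$,
$$x^2\le n^{-2}+\sum_\delta4\delta^2\mathbb 1(x>\delta),\qquad\sum_\delta\delta^2\mathbb 1(x>\delta/3)\le12x^2.$$
So with probability at least $1-e^{-3\Lambda}$, every $w\ge0$ satisfies
$$Q(w)\le\bar Q(w):=C\big(\lambda L|w|_2^2+\rho^2\Lambda^3|w|_1^2\big).$$
We always have $W_I\cdot S_I\le2\rho KL$. Together with (7), this gives
$$\mathbb E_0[W_I\cdot S_I]\lesssim\sqrt{B\lambda L\,\mathbb E_0|W_I|_1}+\rho\sqrt B\Lambda^{3/2}\,\mathbb E_0|W_I|_1+\rho KLe^{-3\Lambda}.$$
By the Cauchy–Schwarz inequality, the sum over intervals of one length is at most $C(\sqrt{B\lambda nK}+\rho\sqrt B\Lambda^{3/2}K)$. Summing over lengths proves (2).

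To prove (3), we use the Chernoff bound. With probability at least $1-e^{-3\Lambda}$, each set $\{g_j\ne0\}$ receives at most $C(L/K+\Lambda)$ samples during $I^-$. On this event there are two cases.

- If $L\ge K$, disjointness gives $Q(w)\le C\Lambda\lambda L|w|_2^2$. By (7), this length contributes at most $C\sqrt{\Lambda B\lambda nK}=C\rho\sqrt{\Lambda nB}$.
- If $L<K$, then $|S_I|_\infty\le C\rho\Lambda$. This length contributes at most $C\rho\Lambda K$.

The exceptional events are handled as before, and summing over lengths proves (3). ∎

## Appendix C. Proofs of Lemmas 4.4 and 4.5

*Proof of Lemma 4.4.* The last identity is trivial at time $0$. If it holds at time $t-1$, the independence of $U_t$ from the past gives the first identity at time $t$. Now take $v=\mathbb 1(y_t^j>H)$ or $v=\mathbb 1(M_t\in E,\,y_t^j\le H)$, and condition on $M_t$. This gives the other two identities at time $t$. ∎

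*Proof of Lemma 4.5.* Let $\hat\mu$ be the sum of the point masses at the $G_l$. Let $\mu$ be the sum of their conditional laws given $F^{l-1}$. Both measures have mass $n$. For a fixed set $A$, successive conditioning gives
$$\mathbb E\exp\{\beta\hat\mu(A)-e^\beta\mu(A)\}\le1.$$

For each $\delta$, put $q=\lceil72\Lambda/\delta^2\rceil$. At most $K^q\le e^{q\Lambda}$ vectors $v$ are averages of $q$ standard basis vectors. Write $A_v=\{x:|v\cdot x|>2\delta/3\}$. Except with probability $\sum_\delta e^{-4q\Lambda}\le e^{-3\Lambda}$, all $\delta$ and all such $v$ satisfy
$$\beta\hat\mu(A_v)\le e^\beta\mu(A_v)+5q\Lambda.$$

Fix an outcome in this event and a probability vector $w$. Form $v$ by sampling $q$ basis vectors independently from $w$. For each $x\in[-1,1]^K$, Hoeffding's inequality bounds the probability of $|(v-w)\cdot x|>\delta/3$ by $2e^{-4\Lambda}$. So for some $v$, the set of such $x$ has $(\hat\mu+\mu)$-mass at most $4ne^{-4\Lambda}\le e^{-\Lambda}$. In particular, it contains no $G_l$. Therefore
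$$\hat\mu\{|w\cdot x|>\delta\}\le\hat\mu(A_v)\le e^\beta\mu\{|w\cdot x|>\delta/3\}+1+5q\Lambda/\beta,$$
which is the claim. ∎

## Appendix D. Upper Bounds

*Proof of Lemma 3.1.* Each coefficient is averaged over $n_K$ samples, where $1/n_K\lesssim\sigma_K^2\log^2n$. For the levels in use, $\|\phi\|_\infty\sigma_K\lesssim1$. Since $f$ is bounded, Bernstein's inequality and a union bound give
$$|\hat\theta-\theta|\lesssim\sqrt{\frac{\log n}{n_K}}+\frac{\|\phi\|_\infty\log n}{n_K}\lesssim\sigma_K\log^3n$$
for all coefficients, with probability at least $1-n^{-3}$. This bound also absorbs clipping and rounding. Hence $|\hat\theta-\theta|\le\eta_K/2$ for large $n$.

A coefficient that is retained, or falls below the threshold, incurs an error of at most $|\theta|\wedge(3\eta_K/2)$. This gives the first term of (1).

Any other coefficient was displaced by $m$ retained ones, each of true magnitude at least $|\theta|/3$. Thus $K>m$ and $|\theta|\le3a_Km^{-1/p}$, which gives the second term. No error exceeds $|\theta|$, so the norm check in step 4 is not triggered. ∎

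The exceptional event adds $O(1/n)$ to the risk. There are $O(\log n)$ levels, so it suffices to maximize (1) over $K$ and add the omitted levels. We ignore logarithmic factors and treat the two summands of $\sigma_K^2$ separately.

**Barron classes.** Take $p=1$, $a_K=K^{-\alpha}$ and $e_K=K^{-2\alpha}$. The second term of (1) is at most $m^{-1-2\alpha}$, and the omitted levels contribute $O(1/n)$. The first term is $\min\{K\sigma^2,\sigma K^{-\alpha},K^{-2\alpha}\}$.

For $\sigma^2=1/n$, this is at most $n^{-(2\alpha+1)/(2\alpha+2)}$. For $\sigma^2=(K\wedge n)/(nB)$, the middle entry peaks at $K=n$ because $\alpha<1/2$, and there it equals $n^{-\alpha}B^{-1/2}$. In addition,
$$\min\{K^{1/2-\alpha}(nB)^{-1/2},\,K^{-2\alpha}\}\le(nB)^{-2\alpha/(2\alpha+1)}.$$
This proves the upper bound in Theorem 5.1.

**Besov classes.** We use the summed Whitney inequality (see [21]). Over the dyadic cubes $I$ of side $2^{-j}$,
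$$\sum_I\inf_{\deg P<r}\|f-P\|_{L_p(I)}^p\lesssim\omega_r(f,2^{-j})_p^p.$$
Beyond the first level, each wavelet is supported on a dyadic cube and is orthogonal to these polynomials. Each cube carries $O(1)$ wavelets. Hölder's inequality therefore permits $a_K\asymp K^{1/p-1/2-\alpha}$. Boundedness of $f$ gives $|\theta|_\infty\lesssim K^{-1/2}$, so we may take $e_K\asymp K^{-\alpha p}$. The omitted levels contribute $O((nB)^{-\alpha p/2})$.

The first term of (1) is at most $\min\{x,\,x^{1-p/2}K^{-\alpha p}\}$, with $x=K/n$ or $x=K^2/(nB)$. The first entry increases with $K$, and the entries cross when $x=K^{-2\alpha}$. Their common value there is $n^{-2\alpha/(2\alpha+1)}$ or $(nB)^{-\alpha/(\alpha+1)}$, respectively. Beyond the crossing, the second entry is a power of $K$. It is thus bounded by the larger of its values at the crossing and at $K=\sqrt{nB}$, and the latter is at most $(nB)^{-\alpha p/2}$.

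The weighted arithmetic–geometric mean inequality gives
$$(nB)^{-\alpha/(\alpha+1)}\le n^{-2\alpha/(2\alpha+1)}+B^{-2\alpha}.$$
If $\alpha p\ge1$, then $\alpha p/2\ge\alpha/(\alpha+1)$, so $(nB)^{-\alpha p/2}$ is absorbed as well.

The second term of (1) is of order $\min\{(K/m)^{2/p-1}K^{-2\alpha},K^{-\alpha p}\}$ for $K>m$. If $\alpha\ge1/p-1/2$, it is at most $m^{-2\alpha}$. Otherwise $\alpha p<1$, and it peaks at $K=m^{1/(1-\alpha p)}$ with value $m^{-\alpha p/(1-\alpha p)}$. This proves the upper bound in Theorem 5.2. ∎

## Appendix E. Lower Bounds

### E.1 A Reduction to Selection

**Lemma E.1.** Let $\psi_1,\dots,\psi_K$ be orthogonal with $\|\psi_j\|_{L_2}^2=v$, and let $1\le k\le K/4$. Suppose $f_S=\sum_{j\in S}\psi_j$ belongs to $\mathcal F$ whenever $|S|=k$. A $B$-bit procedure has maximal risk at least $kv/16$ under any one of these conditions:

- (a) $k\ge4B$.
- (b) For each $S_0$ of size $k-1$, there is a sample law $P_0$ with the following property. The laws of the output under $P_0$ and under $f_{S_0\cup\{j\}}$ are within $1/3$ in total variation, on average over $j\notin S_0$.
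- (c) $nv\le1/4$. This case needs no memory restriction.

*Proof.* Draw $S$ uniformly, and let $f_{\hat S}$ be the member of the family nearest to $\hat f$. Then $\|\hat f-f_S\|^2_{L_2}\ge v|S\setminus\hat S|/2$. It suffices to show $\mathbb E|S\setminus\hat S|\ge k/8$.

Under (a), $\hat S$ takes at most $2^B$ values for each seed. Hoeffding's inequality for sampling without replacement gives $\mathbb P(|S\cap\hat S|\ge3k/4)\le2^Be^{-k/2}\le1/2$.

Under (b), write $S=S_0\cup\{j\}$ with $j$ uniform in $S$. Then $\mathbb P(j\in\hat S)\le k/(K-k+1)+1/3\le2/3$.

Under (c), Pinsker's inequality gives (b), with $P_0$ the sample law under $f_{S_0}$. ∎

### E.2 Barron Classes

At least a fraction $1-\sum_{i\ge2}i^{-d}\ge1/3$ of the vectors in $[q]^d$ have greatest common divisor one. Any two such vectors are linearly independent. So there are $K$ pairwise linearly independent frequencies $\nu_j$ whose cosines have indices $O(K)$ in our ordering. Put $\psi_j(x)=h\cos(2\pi\nu_j\cdot x)$. Then $v=h^2/2$, and $f_S\in\mathcal A^s$ if $kh\le cK^{-\alpha}$.

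First take $k=\lfloor K/4\rfloor$ and $h=cK^{-1-\alpha}$, so that $kv\asymp K^{-1-2\alpha}$. Condition (c) holds for $K=\lceil n^{1/(2\alpha+2)}\rceil$, and condition (a) holds for $K=16B$. These choices give the first two terms of Theorem 5.1.

For the third term, take
$$K=\big\lfloor n\wedge(nB)^{1/(2\alpha+1)}\big\rfloor,\quad\sigma=\sqrt{K/(nB)},\quad k=\lfloor K^{-\alpha}/\sigma\rfloor,\quad h=\sigma/\log^5n.$$
Then $1\le k\lesssim\sqrt K$, and $f_S\in\mathcal A^s$ for large $n$. Also $kv\asymp\sigma K^{-\alpha}/\log^{10}n$, and $\sigma K^{-\alpha}$ has the order of the third term. It remains to verify (b).

Write $e=Y-f_{S_0}(X)$, and let $\varphi$ be the standard normal density. Under $P_0$, let $X$ be uniform and let $e$ be independent of $X$ with density
$$\bar\varphi(e)=\int_0^1\varphi(e-h\cos2\pi u)\,du.$$
For $j\notin S_0$, define
$$g_j=\Big\{\frac{\varphi(e-\psi_j(X))}{\bar\varphi(e)}-1\Big\}\mathbb 1(|e|\le\log n).$$
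The phases $\nu_j\cdot X \bmod 1$ are uniform and pairwise independent. Given $e$, the $g_j$ therefore have mean zero and are pairwise uncorrelated. Assumption 2.1 holds with $\rho=Ch\log n$.

The law $(1+g_j)P_0$ agrees with the sample law under $f_{S_0\cup\{j\}}$ on $\{|e|\le\log n\}$. Their $n$-fold products thus differ by $o(1)$ in total variation. There are at least $K/2$ candidates and $K\le n$, so (2) bounds the average distance by
$$C(\log n)^3\rho/\sigma+o(1)=o(1).$$
This proves Theorem 5.1. ∎

### E.3 Besov Classes

Divide $[0,1]^d$ into $K=q^d$ cubes. Fix a nonzero smooth $\psi$, compactly supported in $(0,1)^d$, with $|\psi|\le1$. Let $\psi_j$ be $h$ times its rescaled copy on cube $j$. Then $v\asymp h^2/K$. Bounding the modulus by the $L_p$ norms of $f_S$ and of its $r$-th derivatives gives
$$\omega_r(f_S,u)_p\lesssim h(k/K)^{1/p}\min\{1,(qu)^r\}\le h(k/K)^{1/p}K^\alpha u^s.$$
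Hence $f_S\in\mathcal B_p^s$ if $h\le1$ and $h(k/K)^{1/p}\le cK^{-\alpha}$.

Each row below satisfies this constraint and $k\le K/4$ for large $n$. The last three rows assume $\alpha p<1$.

| $K$ | $k$ | $h$ | Condition | Order of $kv$ |
|---|---|---|---|---|
| $\asymp n^{1/(2\alpha+1)}$ | $\lfloor K/4\rfloor$ | $cK^{-\alpha}$ | (c) | $n^{-2\alpha/(2\alpha+1)}$ |
| $\asymp B$, at least $16B$ | $\lfloor K/4\rfloor$ | $cK^{-\alpha}$ | (a) | $B^{-2\alpha}$ |
| $\asymp B^{1/(1-\alpha p)}$ | $4B$ | $c$ | (a) | $B^{-\alpha p/(1-\alpha p)}$ |
| $\asymp n$ | $\lceil K^{1-\alpha p}\rceil$ | $c$ | (c) | $n^{-\alpha p}$ |
| $\asymp\sqrt{nB}$ | $\lceil K^{1-\alpha p}\rceil$ | $\log^{-5}n$ | (b) | $(nB)^{-\alpha p/2}\log^{-10}n$ |

The first and fourth rows confirm that $B=n$ gives the batch rate. Only condition (b) in the last row remains to be checked.

Let $P_0$ be the sample law under $f_{S_0}$. For $j\notin S_0$, put $e_j=Y-f_{S_0}(X)-\psi_j(X)/2$ and
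$$g_j=\big\{\exp(\psi_j(X)e_j)-1\big\}\mathbb 1(|e_j|\le\log n).$$
Two normal laws of equal variance give the same mass to an interval centered midway between their means. Hence $\mathbb E_0g_j=0$. The $g_j$ have disjoint supports of probability at most $1/K$, and $|g_j|\le\rho:=2h\log n$.

As in Section E.2, the truncation changes the law of the whole sample by $o(1)$. Inequality (3) bounds the average distance by $C\rho\log^3n+o(1)=o(1)$. This proves Theorem 5.2. ∎
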